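# Essential dimension of congruence covers: the conjectures of Brosnan and Brosnan–Fakhruddin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the essential $p$-dimension of a crystalline mod $p$ local system below by the rank of its Kodaira–Spencer map. We prove the same bound for de Rham local systems modulo high powers of $p$. This gives the Brosnan–Fakhruddin conjecture for the cohomology of every smooth projective family, and for the adjoint variation on every Shimura variety. We also prove Brosnan's conjecture in full: multiplication by $p$ on an abelian variety in characteristic zero is $p$-incompressible for every prime $p$.

## 1. Introduction

Let $F$ be the function field of an irreducible variety $B$ over an algebraically closed field $k$ of characteristic zero, and let $E$ be a finite étale $F$-algebra. The *essential dimension* $\operatorname{ed}(E)$ is the least transcendence degree of a field $k\subset F_0\subset F$ over which $E$ is defined. The *essential $p$-dimension* $\operatorname{ed}(E;p)$ is the minimum of $\operatorname{ed}(E\otimes_FF')$ over finite extensions $F'/F$ of degree prime to $p$.

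For a finite cover or finite local system on $B$, we apply these definitions to the generic fibre. A cover is *$p$-incompressible* if its essential $p$-dimension is $\dim B$.

**Conjecture 1** (Brosnan–Fakhruddin [BF, Conjecture 1]). Let $\mathbb H$ be a torsion-free integral variation of Hodge structure on a smooth irreducible complex variety, with period image of dimension $d$. There is $N$ such that $\operatorname{ed}(\mathbb H/p^n;p)\ge d$ for all prime powers $p^n\ge N$.

**Conjecture 2** (Brosnan [FS, Conjecture 6.1]). For every abelian variety $A$ in characteristic zero and every prime $p$, the cover $[p]\colon A\to A$ is $p$-incompressible.

### Previous results

The following was known about Conjecture 1.

- Farb, Kisin and Wolfson [FKW1] treated $\mathcal A_g$, $\mathcal M_g$, and Shimura varieties of Hodge type under an ordinarity hypothesis at $p$. Fakhruddin and Saini [FS] removed that hypothesis for certain unitary groups.
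- Brosnan and Fakhruddin [BF] obtained bounds from monodromy at the boundary, which are sharp for tube domains with a zero-dimensional rational boundary component. Chen [Ch] extended these to mixed Shimura varieties.
- Farb, Kisin and Wolfson [FKW2] treated irreducible Hermitian domains when the $\mathbb Q$-rank equals the real rank, with lower bounds on $p$ outside the tube case.

The last two approaches need a boundary. For a general variation, Nori proved a weaker statement about the integral local system itself, which gives no bound at finite level [BF, Appendix A].

Conjecture 2 was proved in [FS] for $\dim A\le3$ and a set of primes of positive density, and in [FKW2] for $p$ sufficiently large in terms of $A$. Kollár and Zhuang [KZ] proved $\operatorname{ed}([n])=\dim A$ for all $n\ge2$. That statement does not allow auxiliary covers of degree prime to $p$.

### New results

Call $\mathbb H$ *motivic* if, on a dense open subset of $B$, the variation $\mathbb H_{\mathbb Q}$ is a Tate twist of $\pi(R^if_*\mathbb Q)$. Here $f$ is smooth and projective, and $\pi$ is a flat idempotent whose value at one point is an algebraic correspondence, or more generally a motivated one in the sense of [An].

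This class contains every $R^if_*\mathbb Z/\text{torsion}$ and its primitive part. By [An], it contains every subvariation of the cohomology of an abelian scheme. The Hodge conjecture would imply that it contains every variation of geometric origin.

**Theorem A.** *Conjecture 1 holds for:*

1. *every motivic variation;*
2. *the variation given by a lattice in $\operatorname{Lie}G^{\rm ad}$ on a connected component of any Shimura variety $\mathrm{Sh}(G,X)$ of neat level.*

Thus the principal congruence covers of level $p^n$ of any Shimura variety, including compact and exceptional ones, are $p$-incompressible for all but finitely many prime powers. We do not prove Conjecture 1 for arbitrary variations.

**Theorem B.** *Conjecture 2 holds.*

Theorem A follows from two $p$-adic results. Put $C=\mathbb C_p$. A filtered connection $V$ satisfying Griffiths transversality has a Kodaira–Spencer map $\theta_V\colon T\to\operatorname{End}(\operatorname{gr}V)$. Write $\operatorname{rk}\theta_V$ for its generic rank.

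**Theorem C.** *Let $p\ge3$, and let $\mathcal B$ be smooth over $W=W(\mathbb F_q)$ with geometrically irreducible fibres. Let $\mathbb L$ be an $\mathbb F_p$-local system on $\mathcal B[1/p]$. Suppose that on the rigid generic fibre of the $p$-adic completion of $\mathcal B$ we have $\mathbb L\cong\mathbb D(M)$, where $M$ is a Fontaine–Faltings module killed by $p$ with weights in $[0,p-2]$. Then $\operatorname{ed}(\mathbb L_C;p)\ge\operatorname{rk}\theta_M$.*

**Theorem D.** *Let $p$ be any prime, and let $B$ be a smooth geometrically irreducible variety over a finite extension of $\mathbb Q_p$. Let $\mathbb L$ be a de Rham $\mathbb Z_p$-local system on $B$, with associated filtered connection $V$. Then $\operatorname{ed}(\mathbb L_C/p^n;p)\ge\operatorname{rk}\theta_V$ for all large $n$.*

Theorem C also removes the ordinarity hypothesis of [FKW1] at odd primes.

**Corollary E.** *On a connected component of a Shimura variety of Hodge type, with neat level hyperspecial at $p\ge3$, the $p$-torsion of the universal abelian scheme is $p$-incompressible.*

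### Method

We start from the description of Faltings' functor $\mathbb D$ [Fa] worked out by Liu, Yang and Zuo [LYZ]. In it, Galois acts on periods by a Taylor expansion of the connection, and modulo $p$ the periods solve an explicit Frobenius equation.

We show that a compression forces the cover to split on $p$-adic discs of every radius less than $|p|^{1/(p-1)}$ along its fibres. The Taylor formula and the Frobenius equation forbid splitting on such large discs in any direction where $\theta\ne0$.

Studying essential dimension at a $p$-adic place, with Kummer theory, is an idea of [FKW1]. We also use Dwork's generic discs and a decompletion argument in the style of Tate and Sen. The link between $\theta$ and the Galois action is familiar from the $p$-adic Simpson correspondence [LZ].

### Conventions

Valuations are real valued, with $v(p)=1$, and $v(p^\flat)=1$ on tilts. The valuation of a matrix is the minimum over its entries. We write $Y^{(p)}$ for the entrywise $p$-th power.

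We use the following monotonicity freely: *if every extension of $F$ splitting $E$ also splits $E'$, then $\operatorname{ed}(E';p)\le\operatorname{ed}(E;p)$.* Indeed, a field of definition $F_0\subset F'$ of $E\otimes F'$ may be taken algebraically closed in $F'$. The absolute Galois group of $F'$ then surjects onto that of $F_0$. The kernel acts trivially on the geometric points of $E$, hence on those of $E'$. In particular, duals and Tate twists do not affect our statements.

## 2. Compressions give large discs

A *good field* is a complete valued extension $K$ of $C$ with value group $\mathbb Q$, together with $C$-linear derivations $\partial_1,\dots,\partial_m$ preserving $O_K$. Scaling by $C^\times$ shows that $v(\partial_kf)\ge v(f)$ for all $f\in K$. For $u\in O_K^m$ put $D_u=\sum u_k\partial_k$.

Our good fields arise as follows. Let $\mathcal R$ be the $p$-adic completion of a smooth $O_C$-algebra with integral special fibre, equipped with $O_C$-linear derivations $\partial_k$. Then $\mathcal R$ is the unit ball of the Gauss valuation on $\mathcal R[1/p]$, and the completed fraction field $K(\mathcal R)$ is good. If $\operatorname{Spa}\mathcal R[1/p]$ is open in $B^{\rm an}$, with $B$ irreducible, then $C(B)\subset K(\mathcal R)$.

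**Lemma 2.1.** *Let $K$ be good, let $C\subset F\subset K$ be a function field, and let $E$ be a finite étale $F$-algebra with $\operatorname{ed}(E;p)\le r$. There are a good finite extension $K'/K$ and a direct summand $\mathcal N\subset O_{K'}^m$ of rank at least $m-r$ such that $E\otimes_FK'$ is defined over the field $\ker D_u$ for every $u\in\mathcal N$.*

*Proof.* Choose $F'/F$ of degree prime to $p$, and a field of definition $F_0\subset F'$ of $E\otimes F'$ with transcendence degree at most $r$. Some field factor $K'$ of $F'\otimes_FK$ has degree prime to $p$ over $K$.

The defect of $K'/K$ is a power of $p$ by Ostrowski's lemma, so it is $1$. The ramification index is $1$ because the value group is divisible. The residue extension has degree prime to $p$, so it is separable. Hence $O_{K'}=O_K[x]$, where the minimal polynomial $P$ of $x$ has $P'(x)$ a unit. Differentiating $P(x)=0$ shows that each $\partial_k$ preserves $O_{K'}$. Thus $K'$ is good.

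Let $(s_j)$ be a transcendence basis of $F_0/C$, and put
$$\mathcal N=\{u\in O_{K'}^m: D_us_j=0\text{ for all }j\}.$$
This is a saturated submodule of rank at least $m-r$, hence a direct summand. In characteristic zero, a $C$-linear derivation killing the $s_j$ kills $F_0$. ∎

**Lemma 2.2.** *Let $K'$ be good, let $D=D_u$ with $u\in O_{K'}^m$, and let $a\in C^\times$ satisfy $v(a)>1/(p-1)$. Let $C'$ be a completed algebraic closure of $K'$, and let $\Omega$ be the Gauss completion of $C'(z)$. Then*
$$\tau(f)=\sum_{j\ge0}D^j(f)\frac{(az)^j}{j!}\in C'\langle z\rangle$$
*defines a $C$-linear isometric field embedding $\tau\colon K'\to\Omega$, and*
$$z\frac{d}{dz}\tau(f)=az\,\tau(Df).\tag{1}$$
*Every finite étale $K'$-algebra defined over $\ker D$ splits after base change along $\tau$.*

*Proof.* For $j\ge1$ we have $v(j!)\le(j-1)/(p-1)$. So the series converges, and $v(\tau(f)-f)\ge v(f)+v(a)$. Leibniz's rule shows that $\tau$ is a ring homomorphism. Termwise differentiation gives (1). Finally, $\tau$ maps $\ker D$ into the algebraically closed field $C'$. ∎

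We always extend $\tau$ to an isometric embedding of the completed algebraic closure $\mathbf K$ of $K'$ into that of $\Omega$. This gives a homomorphism $\operatorname{Gal}(\overline\Omega/\Omega)\to\operatorname{Gal}(\overline K/K')$ for which $\tau$ is equivariant. Periods will be transported by this embedding and by its tilt, also written $\tau$.

## 3. A Schwarz lemma for period matrices

Keep $C'$ and $\Omega$ as above. Put $G=\operatorname{Gal}(\overline\Omega/\Omega)$, and let $\mathcal O$ be the valuation ring of the completion of $\overline\Omega$. Fix $\varepsilon=(1,\zeta_p,\dots)$ and $p^\flat$ in $O_C^\flat$. In $\mathbf A=W(\mathcal O^\flat)$ put
$$\xi=[p^\flat]-p,\qquad\mu=[\varepsilon]-1,\qquad\eta=\mu/\xi .$$
These elements are fixed by $G$. We have $\mathbf A/\xi=\mathcal O$, $\mathbf A/p=\mathcal O^\flat$ and $\mathcal O/p=\mathcal O^\flat/\xi$. We use the same letters for elements of $\mathbf A$ and their images.

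Choose $z^\flat$, and define the surjection $c\colon G\to\mathbb Z_p$ by $\sigma z^\flat=\varepsilon^{c(\sigma)}z^\flat$. Fix $\gamma$ with $c(\gamma)=1$.

Let $t_1,\dots,t_m$ be units of $O_{C'}\langle z\rangle$. Choose $t_k^\flat$ and put
$$\Delta_k(\sigma)=\bigl(\sigma[t_k^\flat]-[t_k^\flat]\bigr)/\xi\in\eta\mathbf A .$$

**Lemma 3.1.** *There are $\delta_k,\lambda_k\in\mathbf A$ such that $\lambda_k$ reduces to $z\,dt_k/dz$ modulo $\xi$ and, for all $\sigma\in G$,*
$$\Delta_k(\sigma)\equiv c(\sigma)\eta\lambda_k+\sigma\delta_k-\delta_k\pmod\mu .$$

*Proof.* Lift $t_k$ to $g=\sum_jg_j[z^\flat]^j$, with $g_j\in W(O_{C'}^\flat)$ tending $p$-adically to zero. Put $\delta_k=([t_k^\flat]-g)/\xi$ and $\lambda_k=\sum_j jg_j[z^\flat]^j$. For $y\in\mathbb Z_p$ we have $[\varepsilon^y]-1\equiv y\mu\pmod{\mu^2}$. Hence $\sigma g-g\equiv c(\sigma)\mu\lambda_k\pmod{\mu^2}$. Divide by $\xi$. ∎

We treat two cases together.

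- **Case 0.** Here $S=\mathcal O$, $S_0=O_\Omega$, and $\nu>0$ is arbitrary.
- **Case $p$.** Here $S=\mathcal O^\flat$, $S_0$ is the valuation ring of the closure of $C'^\flat(z^\flat)$, and $\nu=p/(p-1)$. Note that $S_0/\xi=O_\Omega/p$.

For the rest of this section, $x\equiv y$ means $v(x-y)\ge\nu$. In both cases $\mu\equiv0$, $v(\eta)=1/(p-1)$, and $\sigma x\equiv x$ for $x\in S_0$ and $\sigma\in G$.

**Lemma 3.2.** *Let $Y\in M_h(S)$ and $U\in M_h(S_0)$, with $v(U-1)>1/(p-1)$. If $\sigma Y\equiv Y$ for $\sigma\in\ker c$ and $\gamma Y\equiv UY$, then $(U-1)Y\equiv0$.*

*Proof.* The ring $S_\infty=S^{\ker c}$ is the valuation ring of a perfectoid field, namely the completion of $\Omega(z^{1/p^\infty})$ or its tilt. It has the orthonormal basis $z^\alpha$ over $S_0$, where $\alpha\in\mathbb Z[1/p]\cap[0,1)$. In Case $p$, read $z^\flat$ for $z$.

Fix $\nu'<\nu$. Every entry $x$ of $Y$ is congruent to an element of $S_\infty$ up to valuation $\nu'$. To see this, first approximate $x$ so that it lies in a finite Galois extension of $\operatorname{Frac}S_\infty$. That extension is almost étale, so it contains $y$ with trace $1$ and $v(y)>\nu'-\nu$. Then $\operatorname{Tr}(xy)$ is the required element.

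So, up to valuation $\nu'$, we may write $Y$ as a finite sum $\sum Y_\alpha z^\alpha$ with $Y_\alpha\in M_h(S_0)$. We have $\gamma z^\alpha=\varepsilon_\alpha z^\alpha$, where $\varepsilon_0=1$ and $v(\varepsilon_\alpha-1)\le1/(p-1)$ for $\alpha\ne0$. Comparing coefficients gives
$$v\bigl((\varepsilon_\alpha-U)Y_\alpha\bigr)\ge\nu'.$$
For $\alpha\ne0$, the hypothesis on $U$ shows that the left side equals $v(\varepsilon_\alpha-1)+v(Y_\alpha)$, which is at most $v((U-1)Y_\alpha)$. Hence $v((U-1)Y_\alpha)\ge\nu'$ for all $\alpha$, including $\alpha=0$. Let $\nu'$ tend to $\nu$. ∎

Let $\Theta_1,\dots,\Theta_m\in M_h(S)$ be commuting matrices satisfying the following condition.

**(H)** In Case 0, $\Theta_k\in p^2M_h(O_\Omega)$. In Case $p$, every product of $p-1$ of the $\Theta_k$ vanishes, $\sigma\Theta_k\equiv\Theta_k$ for all $\sigma\in G$, and $\Theta_k\bmod\xi$ lies in $M_h(O_\Omega/p)$.

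Then $\mathcal E(x)=\exp(\sum x_k\Theta_k)$ defines a homomorphism $S^m\to GL_h(S)$. In Case $p$ the exponential is truncated below degree $p$.

**Proposition 3.3.** *Assume (H), and assume $v(z\,dt_k/dz)>0$ for all $k$. Suppose $Y\in M_h(S)$ satisfies*
$$\sigma Y\equiv\mathcal E(\Delta(\sigma))\,Y\qquad\text{for all }\sigma\in G.$$
*Then $\Lambda=\sum\lambda_k\Theta_k$ satisfies $v(\Lambda Y)\ge\nu-\frac1{p-1}$.*

*Proof.* Put $Y_1=\mathcal E(-\delta)Y$. By (H) and Lemma 3.1,
$$\sigma Y_1\equiv\mathcal E\bigl(\Delta(\sigma)-\sigma\delta+\delta\bigr)Y_1\equiv\exp\bigl(c(\sigma)\eta\Lambda\bigr)Y_1 .$$
We have $v(\Lambda)>0$. In Case 0, $\Lambda$ has entries in $S_0$. In Case $p$, it is congruent modulo $\xi$ to a matrix over $S_0$, and $\eta\xi\equiv0$. So in both cases $\exp(\eta\Lambda)\equiv U$ for some $U\in M_h(S_0)$ with $v(U-1)>1/(p-1)$.

Lemma 3.2 gives $(\exp(\eta\Lambda)-1)Y_1\equiv0$. Now $\exp(\eta\Lambda)-1=Q\eta\Lambda$ with $Q\in GL_h(S)$, and $\Lambda$ commutes with $\mathcal E(-\delta)$. Hence $\eta\Lambda Y\equiv0$. ∎

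## 4. A strict bound for Frobenius equations

**Lemma 4.1.** *Let $L$ be an algebraically closed valued field of characteristic $p$, and let $\xi\in L$ have valuation $1$. Let $w\ge1$ and $0\le e_1,\dots,e_h\le w$ be integers, and write $\xi^e=\operatorname{diag}(\xi^{e_i})$. Suppose $Y\in GL_h(L)$ satisfies*
$$Y^{(p)}=P\,\xi^e\,Y,\qquad P\in GL_h(O_L).$$
*Let $Y_-$ consist of the rows of $Y$ with $e_i<w$. There is $\beta$ with $0\le\beta<w/(p-1)$ such that*
$$v(xY_-)\le v(x)+\beta$$
*for every row vector $x$ over every valued extension of $L$.*

*Proof.* The matrix $Y_-$ has full row rank. By Smith normal form, the maximum of $v(xY_-)-v(x)$ over all extensions is attained by a vector over $L$ with $v(x)=0$. So it suffices to show that $v(xY)<w/(p-1)$ whenever $x\in O_L^h$ has $v(x)=0$ and is supported on the indices with $e_i<w$.

Put $Z=\xi^{w/(p-1)}Y^{-1}$. Then
$$Z^{(p)}=Z\,\xi^{w-e}P^{-1}.$$
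This gives $p\,v(Z)\ge v(Z)$, so $Z$ is integral. Over the residue field we get $\overline Z^{(p)}=\overline Z\,\Pi\,\overline P^{-1}$, where $\Pi$ projects onto the coordinates with $e_i=w$. Thus $\overline Z\Pi$ and $\overline Z$ have the same rank, and $\Pi$ is injective on the row space of $\overline Z$.

If $v(xY)\ge w/(p-1)$, then $x$ is an integral combination of rows of $Z$. So $\overline x$ is a nonzero vector in that row space with $\overline x\,\Pi=0$. This is a contradiction. ∎

The strict inequality is what allows weight $p-2$ in Theorem C and $p=2$ in Theorem B.

## 5. Proof of Theorem C

Put $w=p-2$. Choose an affine open $\operatorname{Spf}R$ of the completion of $\mathcal B$, with invertible étale coordinates $T_1,\dots,T_m$ and Frobenius lift $T_k\mapsto T_k^p$. After shrinking, $M$ has an $R/p$-basis $b_1,\dots,b_h$ adapted to the filtration, with $b_i$ of weight $e_i\in[0,w]$. Write
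$$\varphi^{e_i}(b_i)=\sum_ja_{ij}b_j,\qquad(a_{ij})\in GL_h(R/p).$$

Put $\partial_k=\partial/\partial T_k$. Define the matrix $\theta_k$ by $\theta_M(\partial_k)b_i=\sum_j(\theta_k)_{ij}b_j$ in $\operatorname{gr}M$. The $\theta_k$ commute, and $(\theta_k)_{ij}=0$ unless $e_j=e_i-1$.

Let $K=K(R\widehat\otimes_WO_C)$. Let $\overline R$ be the normalization of $R$ in the maximal connected pro-finite-étale cover of $R[1/p]$, and embed it in $\mathbf K$. Let $\kappa\colon R/p\to\overline R^\flat$ be the reduction of the Frobenius-equivariant lift $R\to W(\overline R^\flat)$ sending $T_k$ to $[T_k^\flat]$. Modulo $\xi$, the map $\kappa$ is the natural one.

For $\sigma\in\operatorname{Gal}(\overline K/K)$ put $\Delta_k(\sigma)=(\sigma T_k^\flat-T_k^\flat)/\xi$. This is divisible by $\eta$.

We use the following facts from [Fa, §II]. See [LYZ, §1.3, Lemmas 2.9–2.10, and the proof of Proposition 2.13], with empty boundary divisor.

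**(F1)** The space $\mathbb D(M)$ has dimension $h$. It consists of the $\kappa$-linear maps $f\colon M\to\overline R^\flat/\xi^p$ such that $f(b_i)=\xi^{e_i}y_i$ and
$$(-1)^{e_i}y_i^p=\sum_j\kappa(a_{ij})\xi^{e_j}y_j .$$

**(F2)** Under the isomorphism $\overline R^\flat/\xi^p\cong\overline R/p$ given by taking a $p$-th root, the vector $(f(b_i))$ lifts to a solution in $\overline R^h$ of
$$x_i^p=(-p)^{e_i}\sum_ja'_{ij}x_j,$$
where $(a'_{ij})$ is an invertible matrix.

**(F3)** The Galois action is given by Taylor's formula:
$$\sigma(f(b))=\sum_{|I|<p}\frac{\xi^{|I|}\Delta(\sigma)^I}{I!}\,(\sigma f)\bigl(\nabla(\partial)^Ib\bigr).$$

**Step 1: the period matrix.** A nonzero solution in (F2) satisfies $p\,v(x)\le w+v(x)$, so $v(x)<1$. Therefore $f\mapsto(f(b_i))$ embeds $\mathbb D(M)$ in $(O_{\mathbf K}^\flat/\xi^p)^h$.

Put $P=((-1)^{e_i}\kappa(a_{ij}))$ and $\Psi(x)=P^{-1}(\xi^{-e}x)^{(p)}$. The map $\Psi$ is additive. If $v(x)\ge p$, then
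$$v(\Psi x)\ge p(v(x)-w)\ge v(x)+p.$$
By (F1), each vector $(f(b_i))$ is fixed by $\Psi$ modulo $\xi^p$. Iterating $\Psi$ lifts it to a unique exact fixed point $x(f)$.

Let $Y$ have columns $\xi^{-e}x(f)$, where $f$ runs through a basis of $\mathbb D(M)$. Then $Y$ is integral and $Y^{(p)}=P\xi^eY$. Its columns are $\mathbb F_p$-independent. They are therefore $\mathbf K^\flat$-independent: applying Frobenius to a shortest relation with one coefficient equal to $1$ shows that all its coefficients lie in $\mathbb F_p$.

So Lemma 4.1 applies and gives $\beta<(p-2)/(p-1)$. Choose $a\in C$ with
$$\frac1{p-1}<v(a)<1-\beta.\tag{2}$$

**Step 2: the Galois action.** Suppose $\sigma$ acts trivially on $\mathbb D(M)$. Write $\nabla(\partial)^Ib_i=\sum_jc_{I,ij}b_j$. By Griffiths transversality, $c_{I,ij}=0$ if $|I|+e_j-e_i<0$. The entries with $|I|+e_j-e_i=0$ form the matrix $\theta^I$.

Divide (F3) by $\xi^{e_i}$. For each column $y$ of $Y$ we obtain
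$$\sigma y_i\equiv\sum_{|I|<p}\sum_j\frac{\Delta(\sigma)^I}{I!}\,\xi^{|I|+e_j-e_i}\kappa(c_{I,ij})\,y_j\pmod{\xi^{p-e_i}} .$$
The terms with $I\ne0$ and $|I|+e_j-e_i\ge1$ are divisible by $\eta\xi=\mu$. Also $p-e_i\ge2\ge v(\mu)$. Hence
$$\sigma Y\equiv\exp\Bigl(\sum_k\Delta_k(\sigma)\kappa(\theta_k)\Bigr)Y\pmod\mu.\tag{3}$$

Moreover, $\sigma\circ\kappa\equiv\kappa\pmod\mu$. Indeed, modulo $\mu$ the two maps agree on $\mathbb F_q[T_1^{\pm1},\dots,T_m^{\pm1}]$, over which $R/p$ is étale, and they agree modulo the nilpotent ideal $(\xi)$.

**Step 3: the contradiction.** Suppose $\operatorname{ed}(\mathbb L_C;p)<\operatorname{rk}\theta_M$. Take $K'$ and $\mathcal N$ from Lemma 2.1. The reduction of $\mathcal N$ has dimension greater than $m-\operatorname{rk}\theta_M$. So there is $u\in\mathcal N$ such that $\sum u_k\theta_k$ is nonzero over the residue field of $K'$.

Form $\tau$ from $D_u$ and $a$. By Lemma 2.2, $G$ acts trivially on $\mathbb D(M)$. Put
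$$t_k=\tau(T_k),\qquad t_k^\flat=\tau(T_k^\flat),\qquad\Theta_k=\tau(\kappa(\theta_k)).$$
By (1), $z\,dt_k/dz=az\,\tau(u_k)$. Condition (H) holds by Step 2, and because the $\theta_k$ lower weights. By (3), Proposition 3.3 applies in Case $p$ and gives
$$v(\Lambda\,\tau(Y))\ge1.$$

On the other hand, $\Lambda\bmod\xi=az\,\tau(\sum u_k\theta_k)$, so $v(\Lambda)=v(a)$. The columns of $\Lambda$ with $e_j=w$ vanish. Apply Lemma 4.1 to a row of $\Lambda$ of valuation $v(a)$. By (2),
$$v(\Lambda\,\tau(Y))\le v(a)+\beta<1.$$
This is a contradiction. ∎

*Proof of Corollary E.* Kisin [Ki, §2.3] constructs a smooth model over an unramified base, carrying an abelian scheme $\mathcal A$. Its completions at closed points embed as closed subspaces of the deformation spaces of $\mathcal A[p^\infty]$. Thus the Kodaira–Spencer map is injective on the special fibre. The module $M=H^1_{\rm dR}(\mathcal A)/p$ has weights in $[0,1]$, and $\mathbb D(M)=\mathcal A[p]$ by [Fa, §VII]. Enlarge the residue field, retain one component of the special fibre, and apply Theorem C. ∎

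## 6. Proof of Theorem D

Put $d=\operatorname{rk}\theta_V$, and assume $d>0$. After enlarging the base field $K_0$, choose a small polydisc on which $\operatorname{gr}V$ is free and $\theta_V$ has rank $d$. It contains an open $\operatorname{Spa}R[1/p]$ with $R=O_{K_0}\langle T_1^{\pm1},\dots,T_m^{\pm1}\rangle$.

Define $K$, $\overline R$, an adapted basis $b_i$, and matrices $\theta_k$ as in §5. Replacing $b_i$ by $p^{se_i}b_i$ multiplies each $\theta_k$ by $p^s$. So we may assume $\theta_k\in p^2M_h(R)$.

The de Rham condition gives a filtered horizontal isomorphism
$$\mathbb L\otimes\mathcal O\mathbb B_{\rm dR}\cong V\otimes\mathcal O\mathbb B_{\rm dR}.$$
By [Sc, §6], over the pro-étale cover defined by $\overline R$ we have
$$\operatorname{gr}^0\mathcal O\mathbb B_{\rm dR}=\widehat{\overline R}[1/p][X_1,\dots,X_m],\qquad X_k=(T_k-[T_k^\flat])/\xi,$$
and $\xi\nabla(\partial_k)$ acts on this ring as $\partial/\partial X_k$.

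Let $\mathbf b$ be the column of basis vectors $\xi^{-e_i}b_i$ of $\operatorname{gr}^0(V\otimes\mathcal O\mathbb B_{\rm dR})$. Let $\boldsymbol\ell$ be a column of basis vectors of $\mathbb L$. Write $\mathbf b=P(X)\boldsymbol\ell$, with $P(X)$ invertible. Horizontality gives $\partial P/\partial X_k=\theta_kP$. Hence
$$P(X)=\exp\Bigl(\sum X_k\theta_k\Bigr)Y,\qquad Y=P(0)\in GL_h(\mathbf K).$$

An element $\sigma\in\operatorname{Gal}(\overline K/K)$ fixes $\mathbf b$. It sends $X_k$ to $X_k-\Delta_k(\sigma)$, where now $\Delta_k(\sigma)=(\sigma[T_k^\flat]-[T_k^\flat])/\xi\bmod\xi$. Writing $\sigma\boldsymbol\ell=\rho(\sigma)\boldsymbol\ell$, we obtain
$$\sigma(Y)\rho(\sigma)=\exp\Bigl(\sum\Delta_k(\sigma)\theta_k\Bigr)Y.\tag{4}$$
Multiply $Y$ by a power of $p$ to make it integral.

The map $u\mapsto\theta(u)=\sum u_k\theta_k$ has rank $d$ over $K$. By Smith normal form, there are $Q\in GL_m(O_K)$ and $s_1,\dots,s_d\in K^\times$ such that
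$$v(\theta(u))=\min_{i\le d}v\bigl(s_i(Qu)_i\bigr)$$
over every valued extension of $K$. Put $\beta=\max_iv(s_i)$. Neither $\beta$ nor $Y$ depends on $n$.

Suppose $\operatorname{ed}(\mathbb L_C/p^n;p)<d$. The summand $\mathcal N$ of Lemma 2.1 has rank greater than $m-d$. It therefore contains $u$ with $(Qu)_i$ a unit for some $i\le d$. Thus $v(\theta(u))\le\beta$.

Form $\tau$ from $D_u$ and $a=p^2$. By Lemma 2.2, $\rho(\sigma)\equiv1\pmod{p^n}$ for $\sigma\in G$. By (4), Proposition 3.3 applies in Case 0, with $\nu=n$, $t_k=\tau(T_k)$ and $\Theta_k=\tau(\theta_k)$. Here $\Lambda=p^2z\,\tau(\theta(u))$. Therefore
$$2+\beta\ \ge\ v(\Lambda)\ \ge\ v(\Lambda\,\tau(Y))+v(Y^{-1})\ \ge\ n-1+v(Y^{-1}).$$
This bounds $n$. ∎

## 7. Proof of Theorem A

By monotonicity, it suffices to prove two assertions.

**(a)** For each prime $p$, we have $\operatorname{ed}(\mathbb H/p^n;p)\ge d$ for large $n$.

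**(b)** For all large primes $p$, we have $\operatorname{ed}(\mathbb H/p;p)\ge d$.

Both are independent of the lattice in $\mathbb H_{\mathbb Q}$. Indeed, two lattices agree at almost all primes. At each remaining prime there is $s$ such that triviality of one modulo $p^{n+s}$ implies triviality of the other modulo $p^n$.

The Kodaira–Spencer map is the differential of the period map, so its generic rank is $d$. Essential dimension is algebraic, so we may compute it after transport by any field isomorphism $\mathbb C\cong\mathbb C_p$.

### Motivic variations

We use two comparison theorems for a smooth projective family $f$ with Gauss–Manin connection $V=H^i_{\rm dR}$.

- Over a $p$-adic field, $R^if_*\mathbb Q_p$ is de Rham and is associated with $V$ [Sc, Theorem 8.8].
- Over a smooth $W$-scheme, assume that the Hodge cohomology is locally free and that $p$ is large compared with the relative dimension. Then $V$ is a Fontaine–Faltings module, and $\mathbb D(V)$ is dual to $R^if_*\mathbb Z_p$ [Fa, Theorem 6.2].

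These comparisons are compatible with restriction to a fibre. On a fibre they respect cup products, Künneth decompositions and cycle classes; see [Fa, §§V–VI] and [BS, §3]. Hence they respect the Lefschetz involution and motivated correspondences.

Let $\mathbb H_{\mathbb Q}=\pi(R^if_*\mathbb Q)$, with $\pi$ motivated at a point $x_0$. Take as lattice the image of $R^if_*\mathbb Z$ under $\pi$. By regularity of the Gauss–Manin connection, $\pi$ defines an algebraic horizontal idempotent $\pi_{\rm dR}$ of $V$.

Spread out $B$, $f$, $x_0$, $\pi_{\rm dR}$, and the varieties and cycles defining $\pi_{x_0}$, over a finitely generated subring $\Sigma\subset\mathbb C$. After localizing $\Sigma$ we may assume that:

- $\Sigma$ is smooth over $\mathbb Z$;
- the base $\mathcal B$ is smooth over $\Sigma$, with geometrically irreducible fibres;
- the family is smooth and projective, with locally free Hodge cohomology;
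- the Kodaira–Spencer map of $\pi_{\rm dR}V$ has generic rank $d$ on every fibre of $\mathcal B\to\operatorname{Spec}\Sigma$.

The idempotent $\pi\otimes\mathbb Q_p$ commutes with geometric monodromy and with the Galois action at $x_0$. It is therefore an endomorphism of the étale local system over $\operatorname{Frac}\Sigma$.

For any $p$, embed $\operatorname{Frac}\Sigma$ in a finite extension of $\mathbb Q_p$, and extend this to an isomorphism $\mathbb C\cong\mathbb C_p$. The de Rham comparison takes $\pi$ to a horizontal endomorphism of $V$. This agrees with $\pi_{\rm dR}$ at $x_0$, hence everywhere. Thus $\mathbb H\otimes\mathbb Z_p$ is associated with $\pi_{\rm dR}V$, and Theorem D gives (a).

For large $p$, there is an embedding $\Sigma\to W(\mathbb F_q)$. To construct it, choose a closed point of characteristic $p$, lift its étale coordinates to algebraically independent elements, and apply Hensel's lemma. Again extend to $\mathbb C\cong\mathbb C_p$.

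For large $p$, the idempotent $\pi$ is $p$-integral. Since $\mathbb D$ is fully faithful ([Fa]; [LYZ, §2.3]), $\pi$ induces an idempotent of the Fontaine–Faltings module $V$. As before, it equals $\pi_{\rm dR}$ because the two agree at $x_0$. So $\mathbb H/p$ is dual to $\mathbb D(\pi_{\rm dR}V/p)$. This module has Kodaira–Spencer rank $d$, and Theorem C gives (b).

### Shimura varieties

Here $d$ is the dimension of the Shimura variety. Choose a lattice stable under the level subgroup. Then $\mathbb H\otimes\mathbb Z_p$ descends to the canonical model of the connected component, over a number field. We use two known results.

- At every place above every $p$, this local system is de Rham. Its associated filtered connection is the automorphic one [LZ, Theorem 1.2], [DLLZ, Theorem 1.2].
- For large $p$, up to duality and Tate twist, it is $\mathbb D(M)$ for a Fontaine–Faltings module $M$ on the completion of a smooth integral model. The Kodaira–Spencer map of $M$ is injective modulo $p$. See Esnault–Groechenig [EG] and Bakker–Shankar–Tsimerman [BST, §§5, 7].

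The first result and Theorem D give (a). The second result and Theorem C give (b). ∎

## 8. Proof of Theorem B

Let $g=\dim A$, and suppose $\operatorname{ed}([p];p)<g$. The variety $A$ and the data of a compression are defined over a finitely generated field. We may therefore work over $C$, and assume that $A$ is defined over a finite extension of $\mathbb Q_p$ over which it has semistable reduction.

Let $\mathfrak G$ be the $p$-adic completion over $O_C$ of the identity component of the Néron model. Its special fibre is semiabelian, and its rigid generic fibre is an open subgroup of $A^{\rm an}$. The map $[p]\colon\mathfrak G\to\mathfrak G$ is a torsor under the finite flat group scheme $H=\Gamma[p]$, where $\Gamma=\mathfrak G[p^\infty]$ is a $p$-divisible group.

Let $\omega$ be the module of invariant differentials of $\mathfrak G$, so that $\omega_H=\omega/p$. A homomorphism $\chi\colon H\to\mu_p$ defines
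$$\alpha(\chi)=\chi^*(dT/T)\in\omega/p .$$
Let $\partial_1,\dots,\partial_g$ be a basis of invariant derivations of $\mathfrak G$.

**Step 1: Kummer generators.** Choose a nonempty affine open $\operatorname{Spf}\mathcal R\subset\mathfrak G$ on which, for each $\chi$, the induced $\mu_p$-torsor has an equation $y^p=f_\chi$ with $f_\chi\in\mathcal R^\times$. We claim that
$$\partial_kf_\chi/f_\chi\equiv\langle\partial_k,\alpha(\chi)\rangle\pmod p.\tag{5}$$

Regard $y$ as a unit on $[p]^{-1}(\operatorname{Spf}\mathcal R)$. It satisfies $y^p=[p]^*f_\chi$, and $y(x+s)=\chi(s)y(x)$ for points $s$ of $H$. Since $\partial_k\circ[p]^*=p\,[p]^*\circ\partial_k$, the first identity gives
$$\partial_ky/y=[p]^*(\partial_kf_\chi/f_\chi).$$
Modulo $p$, the derivation $\partial_k$ is tangent to $H$. So the second identity gives $\partial_ky/y\equiv\langle\partial_k,\alpha(\chi)\rangle\pmod p$. Faithful flatness of $[p]$ now proves (5).

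**Step 2: the compression annihilates every $\alpha(\chi)$.** Apply Lemma 2.1 to $K=K(\mathcal R)$ and the generic fibre $E$ of $[p]\colon A\to A$. We get $K'$ and $u\in O_{K'}^g$ with $v(u)=0$, such that $E\otimes K'$ is defined over $F_1=\ker D_u$.

Over $K'$, the $A[p]$-torsor given by $E$ contains the $H(C)$-torsor coming from $\mathfrak G$. Thus each $f_\chi$ becomes a $p$-th power in $K'\overline{F_1}$.

The field of constants $F_1$ is algebraically closed in $K'$. Hence $\operatorname{Gal}(K'\overline{F_1}/K')=\operatorname{Gal}(\overline{F_1}/F_1)$. Kummer theory gives $f_\chi=f_1x^p$ with $f_1\in F_1^\times$ and $x\in K'^\times$. Therefore
$$D_uf_\chi/f_\chi=p\,D_ux/x\in pO_{K'}.$$
By (5),
$$\langle D_u,\alpha(\chi)\rangle=0\ \text{ in }O_{K'}/p\qquad\text{for all }\chi.\tag{6}$$

**Step 3: (6) is impossible.** For odd $p$ this follows from the bound $p^{1/(p-1)}$ of Faltings and Fargues on the cokernel of the Hodge–Tate map. We give an argument that includes $p=2$.

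We use contravariant Dieudonné theory over $A_{\inf}=W(O_C^\flat)$, which holds for all $p$ ([SW, Theorems 14.4.1 and 17.5.2]; [AL, §4]). It is a fully faithful functor $\Gamma\mapsto(M,\varphi)$, where $M$ is free of rank $h=\operatorname{ht}\Gamma$ and $\varphi$ is Frobenius-semilinear. The quotient $M/(p,\xi)$ is functorially the value of the Dieudonné crystal on $O_C/p$, so it contains the Hodge submodule $\omega/p$. There is a basis $b_i$ of $M$, with $e_i\in\{0,1\}$, such that
$$\varphi(b_i)=\varphi(\xi)^{e_i}\sum_ja_{ij}b_j,\qquad(a_{ij})\in GL_h(A_{\inf}),$$
and the $b_i$ with $e_i=1$ reduce to a basis of $\omega/p$. The module of $\mu_{p^\infty}$ has a generator $b$ with $\varphi(b)=\varphi(\xi)b$.

It follows that
$$\operatorname{Hom}(\Gamma,\mu_{p^\infty})=\{x\in M:\varphi(x)=\varphi(\xi)x\}.$$
This is a free $\mathbb Z_p$-module of rank $h$, and it is $p$-saturated in $M$. So a basis of it remains $\mathbb F_p$-independent in $M/p$.

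By functoriality, the element $x_\chi$ attached to $\chi$ reduces modulo $(p,\xi)$ to $\alpha(\chi|_H)$, up to a fixed unit. In $M/p$ we may therefore write
$$x_\chi=\sum_i\xi^{1-e_i}y_ib_i,\qquad y_i\in O_C^\flat .$$
The equation $\varphi(x_\chi)=\xi^px_\chi$ becomes $\sum_iy_i^pa_{ij}=\xi^{1-e_j}y_j$.

Let $\chi$ run through a basis, and let $Y$ have the resulting vectors $y$ as columns. Then
$$Y^{(p)}=\bigl((a_{ij})^{\mathsf T}\bigr)^{-1}\xi^{1-e}\,Y .$$
As in §5, $Y$ is invertible over $C^\flat$. Apply Lemma 4.1 with $w=1$ and exponents $1-e_i$. The submatrix $Y_-$ consists of the rows with $e_i=1$. Modulo $\xi$, its columns are the coordinates of the $\alpha(\chi|_H)$ in a basis of $\omega/p$.

Express $D_u\bmod p$ in the dual basis, and lift it to a row vector $\tilde u$ over $O_{\mathbf K}^\flat$. Then $v(\tilde u)=0$. Equation (6) says that $v(\tilde uY_-)\ge1$. But Lemma 4.1 gives
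$$v(\tilde uY_-)<\frac1{p-1}\le1 .$$
This contradiction proves Theorem B. ∎

## References

- [An] Y. André, *Pour une théorie inconditionnelle des motifs*, Publ. Math. IHÉS 83 (1996).
- [AL] J. Anschütz, A.-C. Le Bras, *Prismatic Dieudonné theory*, Forum Math. Pi 11 (2023).
- [BF] P. Brosnan, N. Fakhruddin, *Fixed points, local monodromy, and incompressibility of congruence covers*, arXiv:2007.01752.
- [BS] L. A. Betts, J. Stix, *Galois sections and p-adic period mappings*, arXiv:2204.13674.
- [BST] B. Bakker, A. Shankar, J. Tsimerman, *Integral canonical models of exceptional Shimura varieties*, arXiv:2405.12392.
- [Ch] Q. Chen, *Lower bounds on essential dimension for congruence covers of mixed Shimura varieties*, arXiv:2605.25628.
- [DLLZ] H. Diao, K.-W. Lan, R. Liu, X. Zhu, *Logarithmic Riemann–Hilbert correspondences for rigid varieties*, J. Amer. Math. Soc. 36 (2023).
- [EG] H. Esnault, M. Groechenig, *Cristallinity of rigid flat connections revisited*, preprint (2023).
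- [Fa] G. Faltings, *Crystalline cohomology and p-adic Galois-representations*, in *Algebraic Analysis, Geometry, and Number Theory*, Johns Hopkins Univ. Press, 1989.
- [FKW1] B. Farb, M. Kisin, J. Wolfson, *The essential dimension of congruence covers*, Compos. Math. 157 (2021).
- [FKW2] B. Farb, M. Kisin, J. Wolfson, *Essential dimension via prismatic cohomology*, Duke Math. J. 173 (2024).
- [FS] N. Fakhruddin, R. Saini, *Finite groups scheme actions and incompressibility of Galois covers: beyond the ordinary case*, arXiv:2102.05993.
- [Ki] M. Kisin, *Integral models for Shimura varieties of abelian type*, J. Amer. Math. Soc. 23 (2010).
- [KZ] J. Kollár, Z. Zhuang, *Essential dimension of isogenies*, arXiv:2402.15362.
- [LYZ] Z. Liu, J. Yang, K. Zuo, *Logarithmic crystalline representations*, arXiv:2504.14246.
- [LZ] R. Liu, X. Zhu, *Rigidity and a Riemann–Hilbert correspondence for p-adic local systems*, Invent. Math. 207 (2017).
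- [Sc] P. Scholze, *p-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013); corrigendum, 4 (2016).
- [SW] P. Scholze, J. Weinstein, *Berkeley Lectures on p-adic Geometry*, Ann. of Math. Studies 207, 2020.
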